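# Decomposing smoothed overcomplete 3-tensors up to the spectral threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the problem of recovering $a_1,\dots,a_n\in\mathbb R^d$ from the tensor $\sum_i a_i^{\otimes3}$. For random components, polynomial-time algorithms reach rank about $d^{3/2}$, which is believed to be the computational threshold. For smoothed components, that is, arbitrary vectors plus small random perturbations, the published guarantees stop at rank linear in $d$.

We give a polynomial-time algorithm for smoothed components of rank up to $d^{3/2-\varepsilon}$, for every fixed $\varepsilon>0$. The unperturbed vectors are arbitrary points of the unit ball, and the perturbations can have length as small as $d^{-c\varepsilon}$ for an absolute constant $c>0$. The algorithm recovers every component to any prescribed inverse polynomial accuracy. It solves logarithmically many sum-of-squares relaxations whose variables describe a decomposition together with a certificate of its uniqueness.

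## 1 Introduction

Decomposing a 3-tensor is a basic step in learning latent variable models from their moments. When the components are linearly independent, simultaneous diagonalization solves the problem [LRA93]. The difficult case is the *overcomplete* one, where the rank $n$ exceeds the dimension $d$.

Progress at superlinear rank has come from the sum-of-squares (SoS) method and has concentrated on random components. Ge and Ma [GM15] reached rank $d^{3/2}/\operatorname{polylog}d$ in quasi-polynomial time. Hopkins, Schramm, Shi, and Steurer [HSSS16] gave a fast spectral algorithm for rank $d^{4/3}/\operatorname{polylog}d$, and noted the lack of an algorithm for overcomplete 3-tensors under mild assumptions on the components. Ma, Shi, and Steurer [MSS16] reached $d^{3/2}/\operatorname{polylog}d$ in polynomial time. They asked whether smoothed 3-tensors can be decomposed even at rank $d^{1.01}$.

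In this work we show that a polynomially small perturbation suffices to reach every exponent below $3/2$.

### 1.1 Smoothed overcomplete tensor decomposition

We use the symmetric version of the model of Bhaskara, Charikar, Moitra, and Vijayaraghavan [BCMV14].

**Problem 1.1** (Smoothed tensor decomposition with dimension $d$, rank $n$, and perturbation $\rho$). Let $\bar a_1,\dots,\bar a_n\in\mathbb R^d$ be arbitrary unknown vectors of norm at most 1. Let $a_i=\bar a_i+\rho g_i$, where the $g_i$ are independent samples from $\mathcal N(0,\frac1d\mathrm{Id})$. Given $T=\sum_i a_i^{\otimes 3}$, recover $a_1,\dots,a_n$.

The vectors $\bar a_i$ may repeat, cancel in pairs, or lie in a subspace of small dimension. The unperturbed tensor need not have a unique decomposition.

**Our results.**

**Theorem 1.2.** *There is an absolute constant $c>0$ such that for all constants $\varepsilon\in(0,\frac12]$ and $\kappa\ge1$ there is an algorithm with running time $d^{O(\kappa/\varepsilon)}$ and the following guarantee. Suppose that*
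$$n\le d^{3/2-\varepsilon}\qquad\text{and}\qquad d^{-c\varepsilon}\le\rho\le1 .$$
*Then for every choice of $\bar a_1,\dots,\bar a_n$, given $T$ and $n$, with probability $1-o(1)$ the algorithm outputs vectors that, after reordering, satisfy $\|\hat a_i-a_i\|\le d^{-\kappa}$ for all $i$.*

The algorithm needs the entries of $T$ only to inverse polynomial accuracy. Section 2 describes the ideas, and Section 4 and Appendix A contain the proof.

| Reference | Technique | Components | Largest $n$ |
|---|---|---|---|
| [LRA93] | simultaneous diagonalization | linearly independent | $d$ |
| [KMW24] | Koszul–Young flattenings | generic, asymmetric | $(2-\varepsilon)d$ |
| [HSSS16] | spectral | random | $d^{4/3}/\operatorname{polylog}d$ |
| [MSS16], [DdL+22] | SoS, spectral | random | $d^{3/2}/\operatorname{polylog}d$ |
| this work | SoS | smoothed, $\rho\ge d^{-c\varepsilon}$ | $d^{3/2-\varepsilon}$ |

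*Table 1: Polynomial-time algorithms for 3-tensors of rank $n$ in dimension $d$.*

The choice $\bar a_i=0$ gives random components, so an exponent above $3/2$ would also break the threshold for random tensors. Wein's low-degree lower bound [Wei23] is evidence that this is impossible.

Theorem 1.2 answers the question of [MSS16] for $\rho\ge d^{-c\varepsilon}$. It does not cover every inverse polynomial $\rho$, nor generic components, and the exponent of its running time is large.

### 1.2 Related work

Kothari, Moitra, and Wein [KMW24] prove that a broad class of algebraic flattenings cannot pass linear rank. They also point out that the approach used for random tensors breaks down in the smoothed model. An SoS identifiability proof for incoherent components appears in [RSS18], but smoothed components can be far from incoherent. For random components, Kivva and Potechin [KP20] obtain exact recovery from a dual certificate, and Jha, Mazzali, and Xu [JMX26] pass $d^{3/2}$ in subexponential time.

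Several of our tools come from earlier work. Computing higher moments by SoS and then diagonalizing is the strategy of [MSS16]. The first two steps of Lemma A.3 adapt estimates of [GM15]. Making an SoS proof part of the program's variables is a device of [HL18, KSS18]. Our certificate is built by the golfing scheme of Gross [Gro11].

## 2 Techniques

**Background and SoS analysis.** For random components, the near-maximizers of $\langle T,x^{\otimes3}\rangle$ on the sphere are close to the $a_i$, and SoS can prove this. For smoothed components the statement is false. If many $\bar a_i$ coincide, the maximizer is near their common value.

**Dual vectors.** The perturbation does provide approximate dual vectors. After a suitable projection, $y_i\propto g_i$ satisfies $\langle y_i,a_i\rangle=1$ and $|\langle y_i,a_l\rangle|\lesssim d^{-1/2}$ for $l\ne i$. The slice of $T$ along $y_i$ then equals $a_ia_i^\top$ up to an error of about $n/d^{3/2}$, in a norm computable from $T$.

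We make dual vectors variables of the program. SoS can then show that components of two decompositions are either very close or nearly orthogonal to each other's duals. This defines a partial matching between any two decompositions $(a_i)$ and $(b_j)$.

**Decompositions that certify themselves.** Suppose a cubic form $Q$ has $\nabla Q(a_i)=a_i$, is small at the unmatched $b_j$, and has small second-order terms. Write $\delta=b_j-a_i$ for matched pairs. Since $\sum_jQ(b_j)=\sum_iQ(a_i)$,
$$\sum_{\text{matched}}\langle a_i,\delta\rangle\approx\tfrac13\sum_{\text{unmatched}}\|a_i\|^2 .$$
If the second decomposition carries such a form too, then
$$-\sum_{\text{matched}}\langle b_j,\delta\rangle\approx\tfrac13\sum_{\text{unmatched}}\|b_j\|^2 .$$
The left sides add up to $-\sum\|\delta\|^2$, so all these terms vanish.

We can construct $Q$ only after whitening the components, and their second moment is unknown. Each decomposition therefore carries its own whitening, and we prove that the two nearly agree.

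**Solving the relaxation repeatedly.** When components cluster, the second-order terms of $Q$ are not small. At each $a_i$ they are large on a subspace of dimension up to about $n/d$. The argument above then bounds the total error only by the error within these subspaces.

We show that the *average* error of a pseudoexpectation has a special form, which we call diffuse, and that diffuse errors nearly avoid these subspaces. The true decomposition is thus at a diffuse displacement from the current solution. Adding this statement as a constraint and solving again halves the error.

## 3 Preliminaries

**Parameters.** We assume that $d$ is large in terms of $\varepsilon$ and $\kappa$, and set
$$D=d^{1/2-\varepsilon},\qquad \eta=D/\sqrt d=d^{-\varepsilon},\qquad\gamma=\eta^{1/20}.$$
Thus $n\le Dd$. In this paper $\tilde O(\cdot)$ hides a factor $d^{Cc\varepsilon}$ with $C$ an absolute constant. This absorbs fixed powers of $1/\rho$ and $\log d$, as well as constants depending on $\varepsilon$ and $\kappa$.

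The parameter $L=\tilde O(1)$ is fixed in Appendix A, and $\mu=L/\sqrt d$. We choose $c$ last, so that each of the finitely many hidden factors is at most $\eta^{-1/100}$. An event holds with overwhelming probability (w.ov.p.) if it fails with probability $d^{-\omega(1)}$.

**Linear algebra.** For matrices, $\|\cdot\|$ is the spectral norm. We identify a sequence of vectors with the matrix having those columns, and $U\odot V$ has columns $u_i\otimes v_i$. We view $T$ as a $d\times d^2$ matrix and write $T(x)$ for its $d\times d$ slice along $x$. Let
$$\Sigma=\mathrm{Id}+TT^\top/D^2,\qquad\|x\|_{\Sigma^{\pm1}}=\|\Sigma^{\pm1/2}x\| .$$
Split the coordinates into two halves, $\mathbb R^d=E_1\oplus E_2$. The block-diagonal part of a matrix $X$ is $\operatorname{bd}(X)$.

**Sum-of-squares proofs.** A system of polynomial constraints *proves* $f\ge0$ if, modulo its equations, $f$ is a sum of squares multiplied by products of its inequalities. A pseudoexpectation $\tilde{\mathbb E}$ of degree $\ell$ *satisfies* the system if it is linear, $\tilde{\mathbb E}1=1$, and $\tilde{\mathbb E}f\ge0$ whenever $f\ge0$ has a proof of degree $\ell$. For our systems, one can be found in time $d^{O(\ell)}$.

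For a constant $\beta>0$, a bound $\|x\|\le\beta$ abbreviates $\|x\|^2\le\beta^2$. A spectral bound $\|X\|\le\beta$ is encoded by writing $\beta^2\mathrm{Id}-X^\top X$ and $\beta^2\mathrm{Id}-XX^\top$ as Gram matrices of new variables. We freely use Cauchy–Schwarz, the fact that $t^2\le\beta t$ proves $t\le\beta$, and
$$\langle v,t\rangle\le\tfrac\beta2\|v\|^2+\tfrac1{2\beta}\|t\|^2. \tag{3.1}$$

The notation $\mathcal P\Vdash f\ge0$ denotes a *constraint* on the program's variables. It says that the premises $\mathcal P$ prove $f\geq0$, in some formal variables and in a fixed constant degree. The coefficients of that proof are new program variables, and the proof identity is imposed coefficient by coefficient. Any polynomials may later be substituted for the formal variables. All program variables are constrained to be at most a fixed power of $d$ in absolute value.

**Negligible terms.** Let $\nu$ be an integer that is a sufficiently large multiple of $\kappa/\varepsilon$. The polynomials in Section 4 have degree $O(\nu)$ and are provably bounded by $d^{O(1)}$, with an exponent independent of $\nu$. Call $f$ *negligible* if the constraints prove $f^2\le d^{O(1)}\eta^{\Omega(\nu)}$. This property survives multiplication by bounded polynomials and sums of polynomially many terms. **In Section 4, polynomial identities and inequalities are SoS statements of degree $O(\nu)$, up to negligible terms.**

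Call $\pi$ *Boolean* if $\pi-\pi^2$ is negligible. We say that $f\ge0$ holds *on* $\pi$ if $\pi f\ge0$. A Boolean $\pi$ with $|\pi|\le\frac12$ is negligible, because $\pi^2\le4(\pi-\pi^2)^2$.

Let $h$ be the polynomial of degree less than $2\nu$ such that $t^\nu$ divides $h(t)$ and $(1-t)^\nu$ divides $1-h(t)$.

**Fact 3.1** ([BCMV14, Sections 2 and 3]).

(a) *Let $U,V$ be $m\times n$ matrices with $n\le m^2/2$, whose entries have been perturbed by independent $\mathcal N(0,\rho^2/m)$ variables. With probability $1-o(1)$, $\sigma_{\min}(U\odot V)\ge\rho^2/m^{O(1)}$.*

(b) *Suppose that $U,V$ have full column rank, that their condition numbers and all column norms of $U,V,W$ are polynomially bounded, and that the lines spanned by the columns of $W$ are inverse polynomially separated. Given $\sum_iu_i\otimes v_i\otimes w_i$ to entrywise accuracy $\beta/\operatorname{poly}$, a randomized polynomial-time algorithm finds every rank-one term to accuracy $\beta$ with high probability.*

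## 4 Smoothed overcomplete tensor decomposition

We first describe the constraints that the algorithm uses.

**Definition 4.1.** A pair of vectors $(a,y)$ is *exposed* if
$$\|a\|\le3,\qquad\|y\|_\Sigma\le L,\qquad\langle y,a\rangle=1,\qquad\|\Sigma^{-1/2}(T(y)-aa^\top)\Sigma^{-1/2}\|\le L\eta .$$

**Definition 4.2.** A *certified decomposition* of $T$ consists of

- components $A=(a_1,\dots,a_n)$ and duals $Y^t=(y_1^t,\dots,y_n^t)$ for $t=1,\dots,6$;
- a symmetric block-diagonal matrix $G$ and its inverse, with $H=G^2$;
- a homogeneous quadratic map $R:\mathbb R^d\to\mathbb R^d$ and a cubic form $Q$;
- matrices $M_1,\dots,M_n\in\mathbb R^{d\times6n}$.

These must satisfy the following constraints.

**(C1)** $\sum_ia_i^{\otimes3}=T$, every $(a_i,y_i^t)$ is exposed, and $|\langle y_i^t,a_l\rangle|\le\mu$ for $l\ne i$.

**(C2)** $H^{-2}=\mathrm{Id}+\operatorname{bd}(AA^\top)/D$, and
$$\|H\|\le1,\qquad\|HA\|^2\le2D,\qquad\|H^{-1}y_i^t\|\le L,\qquad\|H^{-1}Y^t\|^2\le LD .$$

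**(C3)** For every $i$, $R(a_i)=Ha_i$ and $Q(a_i)=\frac13\|Ha_i\|^2$. In the formal variable $v$, the premises $\{\|v\|\le6,\ \|v\|_{\Sigma^{-1}}^2\le\eta\}\Vdash$
$$\begin{aligned}
\|R(a_i+v)-Ha_i\|^2&\le\gamma\|Hv\|^2+L\textstyle\sum_t\langle y_i^t,v\rangle^2,\\
Q(a_i+v)-Q(a_i)-\langle Ha_i,Hv\rangle&\le\tfrac1{10}\|Hv\|^2+L\textstyle\sum_t\langle y_i^t,v\rangle^2+L\|M_i^\top Hv\|^2,\\
\|M_i^\top Hv\|^2&\le\gamma .
\end{aligned}$$

**(C4)** In the formal variables $b,w$,
$$\{(b,w)\text{ exposed},\ \langle w,a_i\rangle^2\le\eta\ \forall i\}\ \Vdash\ \|R(b)\|^2\le\gamma,\quad Q(b)\le\gamma .$$

**(C5)** $\|M_i\|\le L$ for all $i$. In the formal variables $U,\theta,x_1,\dots,x_n$, the premises $\{U=U^\top=U^2,\ \operatorname{Tr}U\le\gamma d,\ Ux_i=x_i,\ \|x_i\|^2\le\theta\ \forall i\}\Vdash$
$$\sum_i\|M_i^\top x_i\|^2\le L\gamma\sum_i\|x_i\|^2+L\gamma^{-2}D\,\theta\operatorname{Tr}U .$$

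Let $\mathcal A$ be this system of constraints. We write $(B,w_j^t,G',H',R',Q',M_j')$ for its variables and keep the unprimed notation for the true decomposition.

**Definition 4.3.** A sequence $\xi_1,\dots,\xi_n\in\mathbb R^d$ is *$\Theta$-diffuse* if it can be written as $\xi_i=e_i+\sum_{k=1}^{\lceil\log_2d\rceil}x_{ik}$, where $\sum_i\|e_i\|^2\le\sqrt\gamma\,\Theta$ and, for each $k$, some orthogonal projector $U_k$ and scalar $\theta_k$ satisfy
$$U_kx_{ik}=x_{ik},\quad\|x_{ik}\|^2\le\theta_k,\quad\sum_i\|x_{ik}\|^2\le10\Theta,\quad\operatorname{Tr}U_k\le\gamma d,\quad\theta_k\operatorname{Tr}U_k\le\gamma^3\Theta/D .$$
With $e_i,x_{ik},U_k,\theta_k$ as new variables, this is a system of polynomial constraints.

> **Smoothed Tensor Decomposition**
>
> **Algorithm 4.4.** Input: $T$ and $n$. Goal: recover $a_1,\dots,a_n$.
>
> - Find a pseudoexpectation $\tilde{\mathbb E}$ of degree $O(\nu)$ that satisfies $\mathcal A$. Set $\Theta=200n$.
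> - While $\Theta>d^{-C\kappa}$, where $C$ is a large absolute constant:
>   - Mark the variables of $\tilde{\mathbb E}$ with $\circ$ and average them out to form the polynomial map
>   $$\xi(b,H')=\tilde{\mathbb E}\sum_kh(\langle w_k^{1\circ},b\rangle)\,(H'b-H^\circ b_k^\circ).$$
>   - Replace $\tilde{\mathbb E}$ by a pseudoexpectation that satisfies $\mathcal A$ and "$(\xi(b_j,H'))_{j\le n}$ is $\Theta$-diffuse". Then halve $\Theta$.
> - Apply Fact 3.1(b) to $\tilde{\mathbb E}\sum_jb_j^{\otimes2}\otimes b_j^{\otimes2}\otimes b_j$.

To measure progress we match the variables $b_j$ with the true components.

**Lemma 4.5.** *Let $(a,y)$ and $(b,w)$ be exposed. Put $p=\langle y,b\rangle$, $p'=\langle w,a\rangle$ and $\pi=h(p')$. Then $\pi$ is Boolean, and $|\pi-p|$, $|\pi-p'|$ and $\|\pi(b-a)\|_{\Sigma^{-1}}$ are $\tilde O(\eta)$. Moreover,*
$$(p-p^2)^2+(p'-p'^2)^2\le\tilde O\big((p^2-p')^2+(p'^2-p)^2\big).\tag{4.1}$$

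*Proof.* Since $T(y)w=T(w)y$, exposure gives $\|pb-p'a\|_{\Sigma^{-1}}\le2L^2\eta$. Pairing with $y$ and with $w$ shows that $|p^2-p'|$ and $|p-p'^2|$ are $\tilde O(\eta)$. We have $|p|,|p'|\le3L$ and
$$(p-p^2)(1+p+p^2)=(p-p'^2)-(p^2-p')(p^2+p').$$
As $1+p+p^2\ge\frac34$, this identity and its counterpart for $p'$ give (4.1).

So $|p-p^2|$, $|p'-p'^2|$ and $|p-p'|$ are $\tilde O(\eta)$, and $p'^2\le4+(p'-p'^2)^2\le5$. The polynomial $h-h^2$ is divisible by $(t-t^2)^\nu$, and $h(t)-t$ is divisible by $t-t^2$. This proves the scalar claims. Finally, $\pi(b-a)=(pb-p'a)+(\pi-p)b-(\pi-p')a$. ∎

Let $\pi_{ij}=h(\langle w_j^1,a_i\rangle)$. For $k\ne j$, the lemma gives $|\pi_{ij}\pi_{ik}\langle w_j^1,b_j-b_k\rangle|=\tilde O(\eta)$, while the inner product is $1\pm\mu$. Hence $\pi_{ij}\pi_{ik}$ is small and Boolean, so it is negligible. The same holds for $\pi_{ij}\pi_{lj}$ with $l\ne i$. Thus $\pi$ is a partial matching. Define
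$$u_i=1-\sum_j\pi_{ij},\qquad u_j'=1-\sum_i\pi_{ij},\qquad\delta_{ij}=\pi_{ij}(b_j-a_i),\qquad s=\sum_iu_i+\sum_ju'_j .$$
Let $\mathcal D$ be the list of all vectors $\delta_{ij}$, $u_ia_i$ and $u_j'b_j$. The *discrepancy* is
$$\Delta=\sum_{v\in\mathcal D}\big(\|Hv\|^2+\|H'v\|^2\big).$$
Since $1=\langle H^{-1}y_i^1,Ha_i\rangle^2\le L^2\|Ha_i\|^2$, and likewise for $b_j$,
$$s\le L^2\Big(\sum_iu_i\|Ha_i\|^2+\sum_ju_j'\|H'b_j\|^2\Big)\le L^2\Delta.\tag{4.2}$$

By Lemma 4.5, the vectors $\pm\delta_{ij}$ satisfy the premises of (C3). On $u_j'$, the pair $(b_j,w_j^1)$ satisfies the premises of (C4) for $A$. On $u_i$, the pair $(a_i,y_i^1)$ satisfies them for $B$.

The theorem follows from three propositions. Only the first is probabilistic. In the other two we fix its certificate and assume $d^{-C\kappa}\le\Theta\le200n$.

**Proposition 4.6** (Existence). *W.ov.p., the smoothed components are the components of a certified decomposition.*

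**Proposition 4.7** (The average error is diffuse). *If $\tilde{\mathbb E}$ satisfies $\mathcal A$ and $\tilde{\mathbb E}\Delta\le\Theta$, then $(\xi(a_i,H))_{i\le n}$ is $\Theta$-diffuse.*

**Proposition 4.8** (Contraction). *Under the same hypotheses, $\mathcal A$ together with "$(\xi(b_j,H'))_{j\le n}$ is $\Theta$-diffuse" proves $\Delta\le\Theta/2$.*

*Proof of Theorem 1.2.* By Proposition 4.6 the first program is feasible, and $\mathcal A$ proves $\Delta\le200n$. By Propositions 4.7 and 4.8, every later program is feasible and the invariant $\tilde{\mathbb E}\Delta\le\Theta$ is maintained. There are $O(\kappa\log d)$ rounds.

We have $\|H^{-1}\|\le4\sqrt d$ and
$$\sum_jb_j^{\otimes5}-\sum_ia_i^{\otimes5}=\sum_{i,j}\big((a_i+\delta_{ij})^{\otimes5}-a_i^{\otimes5}\big)+\sum_ju_j'b_j^{\otimes5}-\sum_iu_ia_i^{\otimes5}.$$
So the final tensor is within $d^{O(1)-C\kappa/2}$ of $\sum_ia_i^{\otimes5}$.

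Fact 3.1(a), applied to two disjoint sets of $\lfloor d/2\rfloor$ coordinates, gives $\sigma_{\min}(A\odot A)\ge d^{-O(1)}$. By (C1), $1/L\le\|a_i\|\le3$ and the lines through the $a_i$ are separated by $1/\tilde O(1)$. For $C$ large enough, Fact 3.1(b) therefore recovers every $a_i^{\otimes5}$ to the accuracy we need. Two partial traces give $\|a_i\|^4a_i$, and hence $a_i$. ∎

*Remark (precision).* Our SoS proofs have constant degree and polynomially bounded coefficients. They lose only a negligible amount if the semidefinite programs are solved to a small enough inverse polynomial tolerance. These errors do not accumulate, since the analysis of a round uses only that its input satisfies $\mathcal A$ and $\tilde{\mathbb E}\Delta\le\Theta$. The same tolerance absorbs a small enough inverse polynomial error in $T$.

### 4.1 Comparing two certified decompositions

Let $m(x)=\sum_{v\in\mathcal D}\langle x,v\rangle^2$. By (C2), for every $t$,
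$$\sum_im(y_i^t)+\sum_jm(w_j^t)\le LD\Delta.\tag{4.3}$$
Our basic identity comes from contracting $T$ with one dual from each decomposition.

**Lemma 4.9.** *Fix $i,j,t$. Write $y=y_i^t$, $w=w_j^t$, $p=\langle y,b_j\rangle$ and $p'=\langle w,a_i\rangle$. On $\pi_{ij}$,*
$$pb_j-p'a_i=Af+Bf'-\sum_{l\ne i,\,k\ne j}\omega_{lk}\delta_{lk},\tag{4.4}$$
*where $\|f\|^2\le\mu^2m(w)$, $\|f'\|^2\le\mu^2m(y)$ and $\sum\omega_{lk}^2\le n\mu^4$. Furthermore,*
$$r:=\sum_{i,j,t}\big(\langle y_i^t,\delta_{ij}\rangle^2+\langle w_j^t,\delta_{ij}\rangle^2\big)\le\tilde O(\eta)\Delta .$$

*Proof.* Put $\alpha_l=\langle y,a_l\rangle$ and $\beta_k=\langle w,b_k\rangle$. Computing $T(y)w$ from both decompositions gives
$$pb_j-p'a_i=\sum_{l\ne i}\alpha_l\langle w,a_l\rangle a_l-\sum_{k\ne j}\beta_k\langle y,b_k\rangle b_k .$$
Inside the inner products, substitute $a_l=\sum_k\pi_{lk}b_k+v_l$ and $b_k=\sum_l\pi_{lk}a_l+v_k'$, where
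$$v_l=u_la_l-\sum_k\delta_{lk},\qquad v_k'=u_k'b_k+\sum_l\delta_{lk}.$$
This yields (4.4) with $f_i=f'_j=0$ and otherwise
$$f_l=\alpha_l\langle w,v_l\rangle,\qquad f_k'=-\beta_k\langle y,v_k'\rangle,\qquad\omega_{lk}=\pi_{lk}\alpha_l\beta_k .$$
The norm bounds follow from $|\alpha_l|,|\beta_k|\le\mu$ and the matching relations.

Now pair (4.4) with $y$ and substitute for $b_k$ once more. We get $p^2-p'=\ell-\sum_{k\ne j}\beta_k\langle y,v_k'\rangle^2$, where
$$\ell=\sum_{l\neq i}\alpha_lf_l+\sum_{l\ne i,\,k\ne j}\big(\pi_{lk}\alpha_lf_k'-\omega_{lk}\langle y,\delta_{lk}\rangle\big).$$
By Cauchy–Schwarz, $\ell^2\le O(n\mu^4)(m(y)+m(w))$. Multiply the identity by $p^2-p'$ and use $|p^2-p'|\le1$ to obtain
$$(p^2-p')^2\le\ell^2+2\mu\,m(y)\le\tilde O(\mu)\big(m(y)+m(w)\big).$$
By symmetry, the same bound holds for $(p'^2-p)^2$.

On $\pi_{ij}$, the quantities $p-1=\langle y,\delta_{ij}\rangle$ and $p'-1=-\langle w,\delta_{ij}\rangle$ are $\tilde O(\eta)$. So $(p-1)^2\le4(p-p^2)^2$, and likewise for $p'$. Apply (4.1), sum over the matching, and use (4.3) and $\mu D=L\eta$. ∎

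Next we show that the two whitenings nearly agree. Let $J=H'^{-1}H$ and $J'=H'H^{-1}$.

**Lemma 4.10.** *We have $\|J-J'\|_F^2\le\tilde O(\gamma)\Delta/D$ and*
$$\|(H-H')A\|_F^2+\|(H-H')B\|_F^2\le\tilde O(\gamma)\Delta .$$

*Proof.* Let $F$ have columns $R(b_j)-\sum_i\pi_{ij}Ha_i$. By (C3), (C4), (4.2) and Lemma 4.9,
$$\|F\|_F^2\le\gamma s+\gamma\Delta+Lr\le\tilde O(\gamma)\Delta .$$
The matrix $\sum_jb_jR(b_j)^\top$ depends on $B$ only through $T$, so it equals $\sum_ia_iR(a_i)^\top=AA^\top H$. Therefore $H'(AA^\top-B\pi^\top A^\top)H=H'BF^\top$, whose squared Frobenius norm is at most $2D\|F\|_F^2$.

Exchanging the decompositions and transposing bounds $H'(BB^\top-B\pi^\top A^\top)H$ in the same way. Hence $X=H'(BB^\top-AA^\top)H$ satisfies $\|X\|_F^2\le\tilde O(\gamma)D\Delta$. By (C2), $J-J'=\operatorname{bd}(X)/D$, which proves the first claim.

Since $\langle J,J'\rangle=d$, expanding both sides verifies that
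$$\|J-J'\|_F^2=\|J-\mathrm{Id}\|_F^2+\|J'-\mathrm{Id}\|_F^2+2\|G'^{-1}G-G'G^{-1}\|_F^2 .$$
The second claim follows from $(H'-H)A=(J'-\mathrm{Id})HA$ and $(H-H')B=(J-\mathrm{Id})^\top H'B$. ∎

We can now carry out the argument sketched in Section 2.

**Lemma 4.11.** *Let $\Gamma=\sum_{i,j}\big(\|M_i^\top H\delta_{ij}\|^2+\|M_j'^\top H'\delta_{ij}\|^2\big)$. Then $\Delta\le\tilde O(\Gamma)$.*

*Proof.* Let $\Delta_0=\sum_{i,j}(\|H\delta_{ij}\|^2+\|H'\delta_{ij}\|^2)$, so that $\Delta\le\Delta_0+18s$. The equation $\sum_jQ(b_j)=\sum_iQ(a_i)$ reads
$$\tfrac13\sum_iu_i\|Ha_i\|^2=\sum_{i,j}\big(Q(a_i+\delta_{ij})-Q(a_i)\big)+\sum_ju_j'Q(b_j).$$
Bound the right side by (C3) and (C4), add the corresponding inequality for $Q'$, and use (4.2). The result is
$$\frac{s}{3L^2}+\sum_{i,j}\langle H'^2b_j-H^2a_i,\delta_{ij}\rangle\le\tfrac1{10}\Delta_0+L(r+\Gamma)+\gamma s .$$
Each summand on the left has the two expressions
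$$\|H'\delta_{ij}\|^2+\langle(J'-J)Ha_i,H'\delta_{ij}\rangle\qquad\text{and}\qquad\|H\delta_{ij}\|^2+\langle(J'-J)^\top H'b_j,H\delta_{ij}\rangle .$$
Average them and apply (3.1). The sum is at least $\frac25\Delta_0-O(D)\|J-J'\|_F^2$. Lemmas 4.9 and 4.10 now give $\Delta\le\tilde O(\Gamma)+\tilde O(\gamma)\Delta$, and the last term can be absorbed. ∎

### 4.2 The average error is diffuse: proof of Proposition 4.7

Write $\xi_i=\xi(a_i,H)=-\tilde{\mathbb E}\sum_j\pi_{ij}(H'b_j-Ha_i)$. On $\pi_{ij}$ we have $H'b_j-Ha_i=H\delta_{ij}+(H'-H)b_j$. So $\|\xi_i\|\le7$, and Lemma 4.10 gives $\sum_i\|\xi_i\|^2\le3\Theta$.

Use (4.4) with $t=1$. On $\pi_{ij}$,
$$\begin{aligned}H'b_j-Ha_i={}&\Big[(H'-H)b_j-(p-1)Hb_j+(p'-1)Ha_i+HAf+H'Bf'\Big]\\&+\Big[(H-H')Bf'-\textstyle\sum\omega_{lk}H\delta_{lk}\Big].\end{aligned}$$
Summed over the matching, the squared norms of the first bracket total $\tilde O(\gamma)\Delta$. This follows from Lemmas 4.9 and 4.10, together with (4.3) and $\mu^2D^2=L^2\eta^2$.

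Let $N$ be the matrix whose columns are those of $(H-H')B$ and all the vectors $H\delta_{lk}$. It does not depend on $i$, and $\|N\|_F^2\le2\Delta$. The second bracket, multiplied by $\pi_{ij}$ and summed over $j$, has the form $Nq_i$ with $\|q_i\|^2\le\mu^2m(y_i^1)+n\mu^4$.

Set $x_i=-\tilde{\mathbb E}Nq_i$ and $S=\tilde{\mathbb E}NN^\top$. From here on we deal with ordinary vectors and matrices. By Cauchy–Schwarz for $\tilde{\mathbb E}$,
$$\sum_i\|\xi_i-x_i\|^2\le\tilde O(\gamma)\Theta,\qquad x_ix_i^\top\preceq\big(\tilde{\mathbb E}\|q_i\|^2\big)\,S,\qquad\operatorname{Tr}S\le3\Theta .$$
In particular, $\sum_i\|x_i\|^2\le10\Theta$.

By (4.3), at most $\tilde O(\gamma)\Theta$ indices have $\tilde{\mathbb E}\,m(y_i^1)>D/\gamma$. For these indices take $e_i=\xi_i$ and $x_{ik}=0$. The other indices satisfy $x_ix_i^\top\preceq\beta S$ with $\beta=\tilde O(\eta^2/(\gamma D))$.

Let $\lambda=3\Theta/(\gamma d)$. Let $U_0$ be the spectral projector of $S$ for $[0,\lambda]$, and let $U_k$ be the one for $(2^{k-1}\lambda,2^k\lambda]$, where $1\le k\le\lceil\log_2d\rceil$. These projectors sum to the identity. For the remaining indices take
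$$x_{ik}=U_kx_i,\qquad e_i=\xi_i-x_i+U_0x_i,\qquad\theta_k=2^k\lambda\beta .$$
Then $\|x_{ik}\|^2\le\theta_k$ and $\operatorname{Tr}U_k\le3\Theta/(2^{k-1}\lambda)\le\gamma d$. Hence $\theta_k\operatorname{Tr}U_k\le6\beta\Theta\le\gamma^3\Theta/D$.

Finally, these indices contribute $\sum\|U_0x_i\|^2\le n\beta\lambda=\tilde O(\eta^2/\gamma^2)\Theta$. So $\sum_i\|e_i\|^2\le\tilde O(\gamma)\Theta\le\sqrt\gamma\,\Theta$. ∎

### 4.3 Contraction: proof of Proposition 4.8

Let $\xi_i=\xi(a_i,H)$ and $\xi_j'=\xi(b_j,H')$, and let $c_i=\tilde{\mathbb E}\sum_kh(\langle w_k^{1\circ},a_i\rangle)$. Up to negligible terms, the numbers $c_i$ lie in $[0,1]$. By (4.2), $\sum_i(1-c_i)\le\tilde O(\Theta)$.

On $\pi_{ij}$, the Boolean polynomials $h(\langle w_k^{1\circ},b_j\rangle)$ and $h(\langle w_k^{1\circ},a_i\rangle)$ differ by $\tilde O(\eta)$, by Lemma 4.5. The square of their difference is Boolean, so the difference is negligible.

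Applying $\tilde{\mathbb E}$ to the $\circ$-variables turns an SoS proof in both sets of variables into an SoS proof in the remaining ones. Thus $\xi_j'-\xi_i=c_i(H'b_j-Ha_i)$ on $\pi_{ij}$, and so
$$\begin{aligned}
H\delta_{ij}&=\pi_{ij}(\xi_j'-\xi_i)+c_i\pi_{ij}(H-H')b_j+(1-c_i)H\delta_{ij},\\
H'\delta_{ij}&=\pi_{ij}(\xi_j'-\xi_i)+c_i\pi_{ij}(H-H')a_i+(1-c_i)H'\delta_{ij}.
\end{aligned}$$
Apply $M_i^\top$ to the first line and $M_j'^\top$ to the second. We bound the three contributions to $\Gamma$.

- Both $(\xi_i)$ and $(\xi'_j)$ are $\Theta$-diffuse. They remain so when unmatched entries are replaced by zero and when the sequence is reindexed through $\pi$. Applying (C5) at each scale $k$ bounds the first contribution by $\tilde O(\sqrt\gamma)\Theta$.
- The second contribution is $\tilde O(\gamma)\Delta$ by Lemma 4.10.
- The third is at most $2\gamma\sum_i(1-c_i)^2\le\tilde O(\gamma)\Theta$ by the last line of (C3).

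Lemma 4.11 now gives $\Delta\le\tilde O(\sqrt\gamma)\Theta+\tilde O(\gamma)\Delta$. By the choice of $\nu$, negligible terms are $o(\Theta)$. Hence $\Delta\le\Theta/2$. ∎

## References

- [BCMV14] A. Bhaskara, M. Charikar, A. Moitra, A. Vijayaraghavan. Smoothed analysis of tensor decompositions. STOC 2014.
- [DdL+22] J. Ding, T. d'Orsi, C.-H. Liu, D. Steurer, S. Tiegel. Fast algorithm for overcomplete order-3 tensor decomposition. COLT 2022.
- [GM15] R. Ge, T. Ma. Decomposing overcomplete 3rd order tensors using sum-of-squares algorithms. RANDOM 2015.
- [Gro11] D. Gross. Recovering low-rank matrices from few coefficients in any basis. IEEE Trans. Inform. Theory, 2011.
- [HL18] S. Hopkins, J. Li. Mixture models, robustness, and sum of squares proofs. STOC 2018.
- [HP93] U. Haagerup, G. Pisier. Bounded linear operators between $C^*$-algebras. Duke Math. J., 1993.
- [HSSS16] S. Hopkins, T. Schramm, J. Shi, D. Steurer. Fast spectral algorithms from sum-of-squares proofs: tensor decomposition and planted sparse vectors. STOC 2016.
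- [Jan97] S. Janson. *Gaussian Hilbert Spaces*. Cambridge University Press, 1997.
- [JMX26] A. V. Jha, D. Mazzali, J. Xu. Tensor decomposition beyond the spectral threshold. arXiv:2612.07768.
- [KMW24] P. Kothari, A. Moitra, A. Wein. Overcomplete tensor decomposition via Koszul–Young flattenings. arXiv:2411.14344.
- [KP20] B. Kivva, A. Potechin. Exact nuclear norm, completion and decomposition for random overcomplete tensors via degree-4 SOS. arXiv:2011.09416.
- [KSS18] P. Kothari, J. Steinhardt, D. Steurer. Robust moment estimation and improved clustering via sum of squares. STOC 2018.
- [LRA93] S. Leurgans, R. Ross, R. Abel. A decomposition for three-way arrays. SIAM J. Matrix Anal. Appl., 1993.
- [MSS16] T. Ma, J. Shi, D. Steurer. Polynomial-time tensor decompositions with sum-of-squares. FOCS 2016.
- [RSS18] P. Raghavendra, T. Schramm, D. Steurer. High-dimensional estimation via sum-of-squares proofs. arXiv:1807.11419.
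- [Tro12] J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.
- [Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
- [Wei23] A. Wein. Average-case complexity of tensor decomposition for low-degree polynomials. STOC 2023.

## A Construction of the certificate: proof of Proposition 4.6

The probabilistic bounds below hold w.ov.p., and we use polynomially many of them. Inequalities in formal variables have exact SoS proofs of constant degree with polynomially bounded coefficients.

### A.1 Concentration tools

**Fact A.1.** *Let all dimensions be polynomial in $d$, and let $s_\alpha,s'_\beta$ be independent standard Gaussians or random signs.*

1. *$\|\sum_\alpha s_\alpha C_\alpha\|^2\le\tilde O(\|\sum C_\alpha C_\alpha^\top\|+\|\sum C_\alpha^\top C_\alpha\|)$* [Tro12].
2. *$\|\sum_{\alpha,\beta}s_\alpha s'_\beta C_{\alpha\beta}\|$ is at most $\tilde O(1)$ times the largest norm of the four block matrices obtained by assigning each of $\alpha,\beta$ to the rows or the columns* [HP93].
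3. *If the $f_{lm}$ are bilinear, the $y_l$ are independent and centered, and $y'$ is an independent copy of $y$, then the moments of $\|\sum_{l\ne m}f_{lm}(y_l,y_m)\|$ are at most those of $4\|\sum_{l,m}f_{lm}(y_l,y'_m)\|$* (decoupling; see [Ver18, Section 6.1]).
4. *A vector-valued polynomial $P$ of constant degree in Gaussians has $\|P\|^2\le\tilde O(\mathbb E\|P\|^2)$* [Jan97, Chapter 6].

### A.2 Dual vectors

The $d\times d^2$ matrix $\mathbb ET$ has nuclear norm at most $\sum_i\mathbb E\|a_i\|^3\le13n$, and $\|\bar A\|_F^2\le n$. Consider the left singular vectors of $\mathbb ET$ with singular value above $130D$, and those of $\bar A$ with singular value above $\sqrt{10D}$. Together they span at most $d/5$ dimensions.

In each of $E_1,E_2$, choose 150 mutually orthogonal subspaces of dimension $d'=\lfloor d/600\rfloor$ that are orthogonal to this span. Group them into 50 triples per half, and let $V$ be the sum of all 300. These choices do not depend on the $g_i$.

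A chosen subspace with projector $\Pi$ defines a *family* $Y=(y_i)$ by $y_i=\frac d{\rho d'}\Pi g_i$. Its vectors are independent samples from $\mathcal N(0,\sigma^2\Pi)$ with $\sigma^2=\tilde O(1/d)$. Different families are independent. Standard Gaussian bounds give
$$\|a_i\|\le3,\qquad\|\Pi_VA\|^2=O(D),\qquad\|y_i\|=\tilde O(1),\qquad\|Y\|^2=\tilde O(D).$$
They also show that $|\langle y_i,a_i\rangle-1|$, $|\langle y_i,a_l\rangle|$ and $|\langle y_i,y_l\rangle|$ are $\tilde O(d^{-1/2})$ for $l\ne i$. For matrices $W$ and $\zeta$ independent of $Y$, Fact A.1(1) gives
$$\|YW\|\le\tilde O\big(\|W\|+\|W\|_F/\sqrt d\big),\qquad\|\zeta\odot Y\|\le\tilde O\big(\max_l\|\zeta_l\|+\|\zeta\|/\sqrt d\big).\tag{A.1}$$

We say that a random object is *free of* some families if it is determined by the parts of the $g_i$ orthogonal to their subspaces.

**Lemma A.2.** *Let $Y,Z$ be distinct families and let $\tau\in\{1,\eta^{-1/4}\}$. Let $I\subseteq[n]$ be free of $Y,Z$, with $|I|\le\tilde O(\tau D)$. Put $N=\sum_{i\notin I}a_i^{\otimes3}$. Then*
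$$\|\Sigma^{1/2}Y_I\|\le\tilde O(\tau),\qquad\|\Sigma^{-1/2}N(Y_I\otimes Z_I)\|\le\tilde O(\tau^2\eta).$$
*If $I=\{i\}$, then also $\|\Sigma^{-1/2}N(y_i)\Sigma^{-1/2}\|\le\tilde O(\eta)$.*

*Proof.* By independence and Fact A.1(4), $\|T-\mathbb ET\|_F=\tilde O(\sqrt n)$. Also $\|T-N\|\le\tilde O(\tau D)$. Hence
$$\|\Pi_VN\|\le\tilde O(\sqrt{Dd}),\qquad\|\Pi_VN\|_F\le9\sqrt n\,\|\Pi_VA\|=O(D\sqrt d).$$
The matrix $\Sigma_N=\mathrm{Id}+NN^\top/D^2$ satisfies $\Sigma_N\preceq\tilde O(\tau^2)\Sigma$. Condition on $I$ and $N$, which leaves $Y_I$ and $Z_I$ Gaussian.

We have $\|Y_I\|=\tilde O(1)$ and
$$\|N^\top Y_I\|\le\tilde O(d^{-1/2})\big(\|\Pi_VN\|_F+\sqrt{|I|}\,\|\Pi_VN\|\big)\le\tilde O(\sqrt\tau D).$$
So $\|T^\top Y_I\|\le\tilde O(\tau D)$, which gives the first bound.

For the second, apply Fact A.1(2) to $\Sigma_N^{-1/2}N(Y_I\otimes Z_I)$. Up to a factor $\tilde O(1/d)$, the four block matrices have norms at most
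$$\|\Pi_VN\|_F,\qquad\sqrt{|I|}\,\|\Pi_VN\|\ \text{ (twice)},\qquad|I|\,\|\Sigma_N^{-1/2}N\|\le|I|D .$$
The resulting bound is $\tilde O(\tau\eta)$. Replacing $\Sigma_N$ by $\Sigma$ costs $\tilde O(\tau)$.

For the third, $\Sigma_N^{-1/2}N(y_i)\Sigma_N^{-1/2}$ is a symmetric Gaussian series. Since $\Sigma_N\succeq\mathrm{Id}$, its variance is at most $\sigma^2\|\Sigma_N^{-1/2}NN^\top\Sigma_N^{-1/2}\|\le\sigma^2D^2$. ∎

The six duals of $a_i$ are the vectors $y_i/\langle y_i,a_i\rangle$ from the first triple of each half. Lemma A.2 with $I=\{i\}$ gives (C1).

Let $G=(\mathrm{Id}+\operatorname{bd}(AA^\top)/D)^{-1/4}$. We have $AA^\top\preceq2\operatorname{bd}(AA^\top)$, and $\|\Pi_VA\|^2=O(D)$ implies $\|H^{-1}\Pi_V\|=O(1)$. These give (C2).

### A.3 Basic maps

We build the parts of $R$ and $Q$ that belong to $E_1$ from the families in $E_2$. The other half is symmetric. Let
$$\Psi=H\Pi_{E_1}+\Pi_{V\cap E_2},\qquad\tilde a_i=\Psi a_i .$$
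Then $\|\Psi\|\le1$, $\|\Psi v\|^2\le O(\|Hv\|^2)$ and $\|\tilde A\|^2=O(D)$. Also, $\Psi$ fixes every family in $E_2$.

Let $Y,Z$ be distinct families in $E_2$. Let $\zeta=(\zeta_l)$ be such that $\zeta$ and $\zeta^\top\tilde A$ are free of $Y,Z$. The associated *basic map* is
$$\varphi[\zeta;Y,Z](v)=\sum_l\langle y_l,v\rangle\langle z_l,v\rangle\,\zeta_l .$$
It satisfies $\varphi(v)=\varphi(\Psi v)$.

**Lemma A.3.** *Suppose $\max_l\|\zeta_l\|=\tilde O(1)$ and $\|\zeta\|^2=\tilde O(D)$. Let $k_i=\zeta^\top\tilde a_i$ and $K_i=Z\operatorname{diag}(k_i)$.*

(a) *$\langle\tilde a_i,\varphi(v)\rangle=\langle\Psi v,t\rangle$ for a vector $t$ with $\|t\|^2\le\tilde O(\|K_i^\top v\|^2+\eta\|\Psi v\|^2)$.*

(b) *The premises of (C3), and those of (C4) with $b=v$, each prove $\|\varphi(v)\|^2\le\tilde O(\eta^{1/8})\|\Psi v\|^2$.*

(c) *The premises of (C3) prove $\|K_i^\top v\|^2\le\tilde O(\eta^{1/4})$.*

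(d) *The matrices $H^{-1}K_i$ satisfy (C5) with $\tilde O(1)$ in place of $L$.*

*Proof.* **Step 1: cross terms.** Define
$$t(u,v)=\sum_l\langle\zeta_l,u\rangle\langle z_l,v\rangle y_l,\qquad\Phi(u,v)=\sum_l\langle\zeta_l,u\rangle^2\langle z_l,v\rangle^2 .$$
The cross terms of $\|t(u,v)\|^2$ equal $(u\otimes v)^\top W(v\otimes u)$, where
$$W=\sum_{l\ne m}\langle y_l,y_m\rangle\,\zeta_lz_l^\top\otimes z_m\zeta_m^\top .$$
After decoupling, $W$ becomes
$$\sum_e\Big(\sum_l\langle y_l,e\rangle\zeta_lz_l^\top\Big)\otimes\Big(\sum_m\langle y_m',e\rangle z_m\zeta_m^\top\Big),$$
where $e$ runs over an orthonormal basis of the subspace of $Y$. Given $\zeta$ and $Z$, the terms are independent and symmetrically distributed, and each factor has norm $\tilde O(\sqrt{D/d})$. Fact A.1(1) with random signs gives $\|W\|\le\tilde O(\sqrt d\cdot D/d)$. Thus
$$\|t(u,v)\|^2\le\tilde O\big(\Phi(u,v)+\eta\|u\|^2\|v\|^2\big).\tag{A.2}$$
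Taking $t=t(\tilde a_i,\Psi v)$ proves (a).

**Step 2: a sufficient condition for (b).** Write $\tilde v=\Psi v$, $u=\varphi(v)$, $\psi_l=\langle\zeta_l,u\rangle$ and $\Phi=\Phi(u,\tilde v)$. Then $\|u\|^2=\langle\tilde v,t(u,\tilde v)\rangle$ and $\|\tilde v\|\le6$.

By (A.1), $\Phi\le\tilde O(\|u\|^2\|\tilde v\|^2)$. So (A.2) gives $\|u\|^4\le\tilde O(\|u\|^2)$. Hence $\|u\|^2=\tilde O(1)$ and $\|\psi\|^2=\tilde O(D)$.

Suppose that $\psi_l^2\le\tilde O(\eta^{1/4})$ for all $l$. We have $\Phi=\langle\tilde v,t'\rangle$ with $t'=\sum_l\psi_l^2\langle z_l,v\rangle z_l$, and
$$\|t'\|^2\le\tilde O(1)\sum_l\psi_l^4\langle z_l,v\rangle^2+\tilde O(d^{-1/2})\|\psi\|^2\Phi\le\tilde O(\eta^{1/4})\Phi .$$
By (3.1), $\Phi\le\tilde O(\eta^{1/4})\|\tilde v\|^2$. Then (A.2) gives $\|t(u,\tilde v)\|^2\le\tilde O(\eta^{1/4})\|\tilde v\|^2$, and (3.1) gives (b).

**Step 3: bounding $\psi_l$.** Let $I=\{m:|\langle\zeta_l,\zeta_m\rangle|>\eta^{1/8}\}$. Lemma A.2 applies to $I$ with $\tau=\eta^{-1/4}$. Two uses of (A.1) give
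$$\Big\|\sum_{m\notin I}\langle\zeta_l,\zeta_m\rangle y_mz_m^\top\Big\|\le\tilde O(\eta^{1/8}).$$
Put $x=Y_I^\top v$, $x'=Z_I^\top v$ and $\chi=\|x\|^2\|x'\|^2$. Then $\psi_l^2\le\tilde O(\chi+\eta^{1/4})$, so it suffices to show $\chi=\tilde O(\eta)$.

Under the premises of (C3), Lemma A.2 bounds both $\|x\|^2$ and $\|x'\|^2$ by $\tilde O(\tau^2\eta)=\tilde O(\sqrt\eta)$.

Under the premises of (C4), with $N$ as in Lemma A.2,
$$xx'^\top=Y_I^\top\big(vv^\top-T(w)\big)Z_I+Y_I^\top N(w)Z_I+(Y_I^\top A_I)\operatorname{diag}(A_I^\top w)(A_I^\top Z_I).$$
Each of the three terms $W'$ satisfies $(x^\top W'x')^2\le\tilde O(\eta)\chi$. For the first two, use exposure and Lemma A.2, noting that $(\tau^2\eta)^2=\eta$. For the third, use $\langle w,a_m\rangle^2\le\eta$ and
$$\|Y_I^\top A_I\|,\ \|A_I^\top Z_I\|\le2+\tilde O(|I|/\sqrt d)=\tilde O(1).$$
Thus $\chi^2\le\tilde O(\eta)\chi$, which completes (b).

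For (c), split $k_i$ at the threshold $\eta^{1/8}$ in the same way. Lemma A.2 bounds the contribution of the large entries by $\tilde O(\sqrt\eta)$, and (A.1) bounds the rest by $\tilde O(\eta^{1/4})$.

**Step 4: proof of (d).** By (A.1), $\|K_i\|=\tilde O(1)$. Let $\Pi$ project onto the subspace of $Z$, and define
$$\mathcal E_i(X)=K_i^\top XK_i-\sigma^2\langle\Pi,X\rangle\operatorname{diag}(k_i)^2,\qquad n_{lm}=\sum_ik_i(l)^2k_i(m)^2 .$$
Then $n_{lm}=\tilde O(D)$ and $\sum_mn_{lm}=\tilde O(D^2)$. We claim that
$$\sum_i\|\mathcal E_i(X)\|_F^2=\sum_{l,m}n_{lm}\langle X,z_lz_m^\top-\mathbb Ez_lz_m^\top\rangle^2\le\tilde O(D)\|X\|_F^2.\tag{A.3}$$

For $l=m$, the vectors $z_l^{\otimes2}-\mathbb Ez_l^{\otimes2}$ are independent, with norm $\tilde O(1)$ and covariance at most $2\sigma^4\mathrm{Id}$. After truncation, the matrix Chernoff bound [Tro12] shows that the sum of their outer products has norm $\tilde O(1+n/d^2)=\tilde O(1)$.

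For $l\ne m$, apply Fact A.1(3) and (2) to the matrix with columns $\sqrt{n_{lm}}\,z_l\otimes z_m$. Its squared norm is
$$\tilde O\Big(\max_{l,m}n_{lm}+\frac1d\max_l\sum_mn_{lm}+\frac1{d^2}\sum_{l,m}n_{lm}\Big)=\tilde O(D).$$
This proves (A.3).

Now assume the premises of (C5) and put $X=\Pi H^{-1}UH^{-1}\Pi$. Then $\|X\|_F^2\le O(\operatorname{Tr}U)$ and $0\le\sigma^2\langle\Pi,X\rangle\le\tilde O(\gamma)$. Let $t_i=K_i^\top H^{-1}x_i$. For some $\beta$ with $\gamma\le\beta\le\tilde O(\gamma)$,
$$\|UH^{-1}K_it_i\|^2=t_i^\top K_i^\top XK_it_i\le\big(\beta+\gamma^{-1}\|\mathcal E_i(X)\|_F^2\big)\|t_i\|^2 .$$
Apply (3.1) to $\|t_i\|^2=\langle x_i,UH^{-1}K_it_i\rangle$ to get
$$\|t_i\|^2\le\beta\|x_i\|^2+\gamma^{-2}\|\mathcal E_i(X)\|_F^2\,\|t_i\|^2 .$$
Use $\|t_i\|^2\le\tilde O(\theta)$ on the right, sum over $i$, and apply (A.3). ∎

### A.4 Interpolating the gradients

Let $\mathcal F_k$ be the sum of $E_1$ and the first $k$ triples of $E_2$. Suppose the target vectors $\xi=(\xi_i)$ lie in $\mathcal F_{k-1}$ and are determined by the projections of the $g_i$ to $\mathcal F_{k-1}$. Let $X,Y,Z$ be the families of the $k$th triple, and let $\alpha_i=\langle\xi_i,\tilde a_i\rangle$. Define
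$$\varphi_k=\tfrac13\big(\varphi[\xi-2X\operatorname{diag}(\alpha);Y,Z]+\varphi[\xi;X,Z]+\varphi[\xi;X,Y]\big),\qquad q_k(v)=\langle v,\varphi_k(v)\rangle .$$
The residuals $\xi_i^+=\xi_i-\nabla q_k(\tilde a_i)$ are valid targets for step $k+1$.

**Lemma A.4.** $\max_i\|\xi_i^+\|\le\tilde O(\|\xi\|/\sqrt d)$ *and* $\|\xi^+\|_F\le\tilde O(\sqrt{D/d})\,\|\xi\|_F$.

*Proof.* Let $\zeta$ be the first argument of one of the three basic maps. By (A.1), its spectral norm, Frobenius norm and largest column norm are at most $\tilde O(1)$ times those of $\xi$. Its contribution to $3\nabla q_k(\tilde a_i)$ is
$$\sum_l\Big(\langle y_l,a_i\rangle\langle z_l,a_i\rangle\zeta_l+\langle\zeta_l,\tilde a_i\rangle\big(\langle z_l,a_i\rangle y_l+\langle y_l,a_i\rangle z_l\big)\Big),$$
with the appropriate two families in place of $Y,Z$.

If $x_i,y_i,z_i$ had inner product exactly 1 with $a_i$, the three terms with $l=i$ would add up to
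$$\big(\xi_i-2\alpha_ix_i-\alpha_i(y_i+z_i)\big)+\big(\xi_i+\alpha_i(x_i+z_i)\big)+\big(\xi_i+\alpha_i(x_i+y_i)\big)=3\xi_i .$$
Their true sum differs from this by $\tilde O(\|\xi_i\|/\sqrt d)$.

Given $g_i$ and everything free of the two families, the terms with $l\ne i$ are independent and centered. By Fact A.1(4), their sum has squared norm
$$\tilde O\big(\|\zeta\|_F^2/d^2+\|\zeta^\top\tilde a_i\|^2/d\big).$$
The first claim follows from $\|\zeta\|_F^2\le d\|\zeta\|^2$. The second follows by summing over $i$ and using $\|\tilde A\|^2=O(D)$. ∎

*Proof of Proposition 4.6.* It remains to construct $R$, $Q$ and the $M_i$.

**Approximate interpolation.** Run 50 steps from $\xi_i=H\Pi_{E_1}a_i$. Each step shrinks the Frobenius norm by a factor of at least $d^{1/5}$, so the last residual has norm at most $d^{-9}$. Put
$$Q_1(v)=\sum_kq_k(\Psi v),\qquad R_1(v)=\Pi_{E_1}\sum_k\varphi_k(v)=\Pi_{E_1}\sum_k(\nabla q_k)(\Psi v).$$
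Define $Q_2,R_2$ by exchanging the halves. Then $\nabla(Q_1+Q_2)(a_i)=H^2a_i$ and $(R_1+R_2)(a_i)=Ha_i$, up to total error $O(d^{-9})$.

**Exact interpolation.** Consider the linear map $\mathcal G:q\mapsto(\nabla q(a_i))_i$ on cubic forms. For a coordinate vector $e$ and an index $i$, run the same iteration from the target that is $H^{-1}e$ at $i$ and zero elsewhere, using the families in the half that does not contain $e$. This gives a form with coefficient norm at most $d^2$ whose image under $\mathcal G$ is within $d^{-9}$ of the corresponding standard basis vector.

Since $nd\le d^{5/2}$, the map $\mathcal G$ has a right inverse of norm at most $d^4$. So we can correct $Q_1+Q_2$ by a cubic form, and $R_1+R_2$ by the gradient of one, both of norm $O(d^{-5})$, to make the identities exact. Call the results $Q$ and $R$. Euler's identity gives $Q(a_i)=\frac13\|Ha_i\|^2$.

**The remaining constraints.** The left sides of the first two inequalities in (C3), and those of (C4), can be bounded piece by piece. The corrections contribute $O(d^{-4})\|Hv\|^2$ to (C3) and $O(d^{-4})$ to (C4), because $\|H^{-1}\|\le4\sqrt d$.

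Consider a basic map from a step $k\ge2$. Lemma A.4 gives $\|\zeta\|_F=\tilde O(D)$ and $\max_l\|\zeta_l\|=\tilde O(\eta)$. By (A.1), the flattening $W=Y(\zeta\odot Z)^\top$ has norm $\tilde O(\eta)$. For $\|v\|\le6$, applying (3.1) to
$$\|\varphi(v)\|^2=\langle\Psi v,W(\varphi(v)\otimes\Psi v)\rangle$$
gives $\|\varphi(v)\|^2\le\tilde O(\eta^2)\|\Psi v\|^2$. The derivative of $\varphi$ at $a_i$ and the quadratic form $\langle\tilde a_i,\varphi(\cdot)\rangle$ are fixed matrices of norm $\tilde O(\eta)$ acting on $\Psi v$. So these maps contribute $\tilde O(\eta)\|Hv\|^2$ to (C3) and $\tilde O(\eta)$ to (C4).

The six basic maps from the first steps satisfy the hypotheses of Lemma A.3. Let $M_i$ be the concatenation of their six matrices $H^{-1}K_i$. Parts (c) and (d) give the last line of (C3) and all of (C5). Under the premises of (C4), part (b) gives $\|R(b)\|^2\le\tilde O(\eta^{1/8})\le\gamma$ and $Q(b)\le\tilde O(\eta^{1/16})\le\gamma$.

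For the first two lines of (C3), write $\varphi(a_i+v)-\varphi(a_i)=\dot\varphi_i(v)+\varphi(v)$, where
$$\dot\varphi_i(v)=\sum_l\big(\langle y_l,a_i\rangle\langle z_l,v\rangle+\langle z_l,a_i\rangle\langle y_l,v\rangle\big)\zeta_l .$$
The terms with $l\ne i$ form a matrix of norm $\tilde O(\sqrt D\cdot d^{-1/2}\cdot\sqrt D)=\tilde O(\eta)$. With part (b),
$$\|\dot\varphi_i(v)+\varphi(v)\|^2\le\tilde O\big(\langle y_i,v\rangle^2+\langle z_i,v\rangle^2+\eta^{1/8}\|Hv\|^2\big).$$
This gives the first line.

The terms of degree at least two in $v$ in $\langle\Psi(a_i+v),\varphi(a_i+v)\rangle$ are
$$\langle\Psi v,\dot\varphi_i(v)+\varphi(v)\rangle+\langle\tilde a_i,\varphi(v)\rangle .$$
Bound them by the preceding inequality, part (a), and (3.1) with a small constant $\beta$. This gives the second line.

The $\tilde O(1)$ coefficients that $L$ must dominate in (C1), (C2), (C3) and (C5) were obtained without reference to $L$. We fix $L=\tilde O(1)$ larger than all of them, and then choose $c$. ∎
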